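# Uniform Mordell–Lang with polynomial dependence on the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a subvariety of degree $d$ of an $n$-dimensional semiabelian variety in characteristic zero, and let $\Gamma$ be a subgroup of rank $r$. We prove that $X\cap\Gamma$ is covered by at most $d^{C}C^{r+1}$ cosets contained in $X$, where $C$ depends only on $n$. This improves the bound $c(n,d)^{r+1}$ of Han, Luo and Yu. Over $\overline{\mathbb Q}$ our bound also holds for a height neighbourhood of $\Gamma$ of radius $(2d)^{-C}$.

## 1. Introduction

Let $K$ be an algebraically closed field of characteristic zero. Let
$$0\to T=\mathbb G_m^t\to G\xrightarrow{\ \pi\ }A\to0$$
be a semiabelian variety of dimension $n=g+t$ over $K$. Let $\overline G$ be the associated $(\mathbb P^1)^t$-bundle over $A$, let $M$ be its boundary divisor, and let $L$ be ample on $A$. As in [HLY], degrees are taken with respect to $L+M$.

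**Theorem 1.** *There is a constant $C=C(n)$ with the following property. If $X\subset G$ is an irreducible closed subvariety of degree $d$ and $\Gamma\subset G(K)$ is a subgroup of finite rank $r$, then $X(K)\cap\Gamma$ is covered by at most*
$$d^{\,C}\,C^{\,r+1}$$
*cosets contained in $X$.*

**Theorem 2.** *Suppose that $K=\overline{\mathbb Q}$ and that $L$ is symmetric, and let $\hat h=h_L+h_M$ be the canonical height. Then Theorem 1 holds with $\Gamma$ replaced by $\Gamma+\{z:\hat h(z)\le(2d)^{-C}\}$.*

**Previous results.** Gao, Ge and Kühne [GGK] proved the bound $c(n,d)^{r+1}$ for abelian varieties. Han, Luo and Yu [HLY] proved it for semiabelian varieties. Ge [Ge] added a height neighbourhood in the abelian case, and uniform height gaps also appear in [Hu, LLY]. These works leave the dependence on $d$ unspecified.

Bounds of the form $(2d)^{C(n)(r+1)}$ were known for tori [Ré02, AV] and for powers of an elliptic curve [DP07]. Rémond's explicit bound for general abelian varieties [Ré00] depends on the Faltings height. For a curve in its own Jacobian, Yu, Yuan and Zhou [YYZ] give an explicit bound that is a polynomial in the genus times an exponential in $r$ with bounded base.

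**What is new.** Our bound is polynomial in $d$, uniformly in $G$. For $\Gamma=0$ this gives polynomial uniform Manin–Mumford and Bogomolov bounds. Moreover, the base of the exponential is independent of $d$, which improves the shape of the bounds above even for tori. We do not compute $C(n)$.

Both factors in Theorem 1 are needed. The curve $x^e+y^e=1$ contains $2e^2$ torsion points. For large $n$, the equation $x_1+\dots+x_n=1$ can have a number of nondegenerate solutions exponential in $r$ [BSSZ].

**Method.** The main step is a lower bound for the essential minimum by the height of $G$ divided by a power of $d$ (§5). A subvariety of very small height yields rational functions on $A$ with small values at torsion points, and such functions force the Faltings height to be small. To separate $d$ from $r$, we use isogenies to put subvarieties in a "round" position (§3). There the inequalities of Mumford and Vojta hold with angles independent of $d$ (§§6–7).

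Several ideas are borrowed.

- Small fibres over torsion points come from Xie and Yuan [XY].
- Ultrafilters are used for height gaps in [Hu, LLY], and [LLY] also obtains small divisors from a Galois closure.
- The abelian part of §5.2 follows the strategy of David and Philippon [DP02].
- Using a height gap in place of Mumford's inequality follows Yuan and [YYZ, HLY].
- Section 7 uses the method of Vojta and Faltings [Fa, Vo, Ré03].

## 2. Conventions

Until §8.2 we work over $\overline{\mathbb Q}$, with $L$ symmetric. Varieties are irreducible, and images are replaced by their closures. The degree of a closed set is the sum of the degrees of its components. "General" means outside a proper closed subset of unspecified degree.

All auxiliary groups and projective spaces have dimension bounded in terms of $n$. Constants in $\ll$, $\asymp$ and $O(\cdot)$ depend only on $n$. Sums over places $v$ carry the usual normalizing weights.

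### 2.1. Heights and framed groups

Let $\eta_1,\dots,\eta_t\in\operatorname{Pic}^0(A)$ be the extension classes of $G$. Their canonical metrics give homomorphisms $\lambda_v:G(\mathbb C_v)\to\mathbb R^t$ extending $\log|\cdot|_v$ on $T$. We have $h_M(x)=\sum_v|\lambda_v(x)|_1$, and $h_L(x)$ is the Néron–Tate height of $\pi(x)$. For integers $p\ge1$,
$$\hat h(x+y)\le2\hat h(x)+2\hat h(y),\qquad p\,\hat h(x)\le\hat h(px)\le p^2\hat h(x).$$
We write $\mu(Y)$ for the essential minimum of $\hat h$ on $Y$.

Let $\mathcal V(G)$ be the direct sum of $A(\overline{\mathbb Q})\otimes\mathbb R$ and the space of integrable $\mathbb R^t$-valued functions on the places. We map $x\in G$ to $(\pi x,\lambda(x))\in\mathcal V(G)$. Then $\sqrt{h_L}$ and $h_M$ are norms on the two summands. If $H=\hat h(x)>0$, put
$$x^*=(\pi x/\sqrt H,\ \lambda(x)/H).$$

Call $G$ *framed* if $L$ is the sixteenth power of a symmetric principal polarization. Write $\eta_j=t_{c_j}^*L-L$ and put
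$$h(A)=\max(1,h_{\rm Fal}(A)),\qquad h(G)=h(A)+\sum_jh_L(c_j).$$
The theta functions $\theta_l$ embed $A$ so that its equations, origin and group law have bounded degree and height $\ll h(A)$ [DP02, Pa].

For $\alpha\in\{0,\pm1\}^t$, translating the $\theta_l$ gives sections $W_{\alpha,l}$ of $L$ on $G$ of weight $\alpha$ under $T$. They extend to sections of $L+M$ that embed $\overline G$ in a projective space $\mathbb P$. Tate's telescoping argument gives, for the canonical metrics,
$$\Big|\log\max_l\|W_{\alpha,l}(x)\|_v-\alpha\cdot\lambda_v(x)\Big|\le\kappa_v,\qquad\sum_v\kappa_v\ll h(G).\tag{2.1}$$
We take $\kappa_v\ge1$ at infinite places. In particular, the Weil height in this embedding is $\hat h+O(h(G))$. Framed groups form a bounded family, so their group laws and invariant vector fields have bounded degree. Groups are framed unless stated otherwise.

### 2.2. Moderate quantities

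Fix a nonprincipal ultrafilter on $\mathbb N$ and a sequence $q$ of real numbers $\ge2$. All objects are sequences, and assertions are meant for almost all indices.

A nonnegative quantity is *moderate* if it is at most $q^C$ for some constant $C$. It is *negligible* if it is at most $q^{-C}$ for every $C$. We write $a\lesssim b$ if $a$ is at most a moderate multiple of $b$.

If a construction has moderate output for every moderate input, then its output is polynomially bounded, with exponent depending only on $n$. To see this, apply it to a sequence of counterexamples. We use the two formulations interchangeably.

A closed set is moderate if its degree is. A homomorphism is moderate if its matrix on the tori is, and if the pullback of the polarization is at most a moderate multiple of $L$. By Bézout's theorem, moderateness is preserved by products, components, and images and preimages under moderate maps. It is also preserved by arbitrary intersections of uniformly moderate sets. Hence stabilizers, singular loci and critical loci of moderate objects are moderate.

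### 2.3. Standard facts

**Zhang's inequalities** [Zh]. For $Y\subset A$ of dimension $k$, we have
$$\hat h(Y):=(\overline L^{k+1}\cdot Y)\asymp\mu(Y)\deg Y.$$
For $Y\subset\mathbb P$, we have $h(\mathrm{Chow}_Y)+\deg Y\asymp(\operatorname{ess}(Y)+1)\deg Y$.

**Arithmetic Bézout** [BGS]. If $Y,Y'\subset G$ are moderate, every component $Z$ of $Y\cap Y'$ satisfies $\mu(Z)\lesssim\mu(Y)+\mu(Y')+h(G)$. The same holds for the intersection with a form of moderate degree, with its height in place of $\mu(Y')$.

**Absolute Siegel lemma** [DP99]. A homogeneous linear system of rank $\rho<u$ in $u$ unknowns, whose equations have height at most $H$, has a nonzero solution of height at most $\frac{\rho}{u-\rho}(H+\log u)+\log u+1$.

**Induction formula** [CLT]. For a nonzero section $s$ of an integrable adelic line bundle $\overline Q$ on a $k$-dimensional projective variety mapping to $A$,
$$\hat h(\operatorname{div}s)=(\overline Q\cdot\overline L^k)+\sum_v\int\log\|s\|_v\,c_1(\overline L)_v^k.\tag{2.2}$$

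## 3. Geometry

Write $\beta:G^m\to G^{m-1}$ for the map $(x_i)\mapsto(x_i-x_{i+1})$. We view tangent spaces inside $\operatorname{Lie}G$. On a product $\prod Y_i$, the kernel of $d\beta$ is $\bigcap T_{y_i}Y_i$. A vector tangent to $Y$ at all general points is tangent to the stabilizer of $Y$. So if this stabilizer is finite, $\beta$ is generically finite on $Y^{\dim G}$.

The *Ueno locus* of $X$ is the union of the positive-dimensional cosets contained in $X$.

**Lemma 3.1.** *If $X$ is moderate and has finite stabilizer, its Ueno locus is a moderate proper closed subset.*

*Proof.* It is a proper closed subset by [Ab]. It is also the projection of the largest closed subset $E$ of $X\times\mathbb P(\operatorname{Lie}G)$ invariant under the tautological vector field $\partial$. Indeed, the Zariski closure of a formal one-parameter subgroup is a subgroup.

If a moderate variety $Z$ is not invariant, it has an equation $F$ of moderate degree with $\partial F|_Z\ne0$. Every invariant subvariety of $Z$ lies in $Z\cap\{\partial F=0\}$. Start with $X\times\mathbb P(\operatorname{Lie}G)$, and repeat this step on each non-invariant component. After boundedly many rounds we obtain $E$. ∎

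Suppose that $t\ge1$ and that $Y$ is a hypersurface dominating $A$. Then $Y$ is the divisor of a sum $\sum_{\alpha\in I}s_\alpha$, where $s_\alpha\ne0$ is a section of weight $\alpha$ of a line bundle pulled back from $A$. Let $S_Y$ be the numerical class of this bundle, and let $\Delta_Y$ be the convex hull of $I$. Then $\deg Y\asymp\deg_LS_Y+\operatorname{diam}\Delta_Y$.

General translates of $m=\dim G$ such hypersurfaces meet in
$$\sum_{J\subset\{1,\dots,m\},\ |J|=g}\Big(\prod_{i\in J}S_{Y_i}\Big)\operatorname{MV}(\Delta_{Y_i}:i\notin J)\tag{3.1}$$
points, where MV is the mixed volume. This is Bernstein's formula, with its usual proof. In a toric bundle adapted to the polytopes, the closures contain no $G$-orbit. By Kleiman's theorem, general translates therefore meet only in $G$, and do so transversally.

Fix an embedding $\overline{\mathbb Q}\subset\mathbb C$, and let $\omega$ be the Riemann form of $L$. For $Y\subset A$ of dimension $k$, let $\Pi_Y$ be the average, with respect to $\omega^k$, of the orthogonal projections of $\operatorname{Lie}A$ onto the spaces $T_yY$.

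**Definition 3.2.** Fix a sufficiently small constant $c_0=c_0(n)>0$. Let $0<\dim Y<\dim G$.

- $Y$ is *full* if $Y+H$ is dense in $G$ for every nonzero moderate connected subgroup $H$.
- If $t=0$, then $Y$ is *round* if $\Pi_Y\le1-c_0$.
- If $t\ge1$, then $Y$ is *round* if it is a hypersurface dominating $A$, the class $S_Y-c_0(\deg Y)L$ is nef, and $\Delta_Y$ contains a coordinate cube of side $c_0\deg Y$.

These notions are invariant under translation. A moderate full variety has finite stabilizer. When $t\ge1$, it is a hypersurface dominating $A$.

**Lemma 3.3.** *Let $m=\dim G$, let $Y_1,\dots,Y_m$ be round, and put $y=\sum\dim Y_i$. On a compactification of $\prod Y_i$ to which $\beta$ extends,*
$$(\beta^*(L+M))^y\gg\prod\deg Y_i.$$

*Proof.* If $t\ge1$, the degree of $\prod Y_i\to G^{m-1}$ is (3.1). The bound follows from monotonicity of mixed volumes and of intersection numbers of nef classes.

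Let $t=0$. Choose the $y_i\in Y_i$ independently at random, and let $P_i$ be the projection onto $(T_{y_i}Y_i)^\perp$. Mixed discriminants are multilinear and monotone on positive semidefinite operators. Hence the expectation of $\det\sum P_i$ is at least $c_0^g$. For $\xi_i\in T_{y_i}Y_i$,
$$\sum|\xi_i-\xi_1|^2\ge\sum|P_i\xi_1|^2\gg\det\Big(\sum P_i\Big)|\xi_1|^2.$$
So the squared singular values of $d\beta$ are $\gg\det\sum P_i$. Integrate their product and apply Jensen's inequality. ∎

**Lemma 3.4.** *Let $G$ be polarized, not necessarily framed. Let $Y\subset G$ be moderate and not a coset, and let $B$ be the abelian subvariety generated by $\pi(Y)-\pi(Y)$. Then $B$ is moderate. There is a moderate surjective homomorphism $f:\pi^{-1}(B)\to G'$, with $G'$ framed, such that $f(Y-y)$ is full and round for $y\in Y$.*

*Proof.* The variety $B$ is a sum of $g$ copies of $\pi(Y)-\pi(Y)$, so it is moderate. Its polarization is therefore pulled back from a principal one by an isogeny of moderate degree. Isogenies are surjective on $\operatorname{Pic}^0$, so the extension classes descend. We may thus assume that $G$ is framed, that $B=A$, and that $0\in Y$.

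*Quotients.* Every moderate connected subgroup $H$ is the identity component of the kernel of a moderate surjection onto a framed group. Indeed, $H\cap T$ is defined by characters of moderate size. Push out along a maximal independent set of them. The image of $H$ then meets the torus trivially, so the new extension classes vanish on $\pi(H)$ and descend to $A/\pi(H)$. The norm endomorphism maps $A/\pi(H)$ by a moderate isogeny onto the complement of $\pi(H)$, which is moderate. Now frame this complement as above.

*Fullness.* Among the moderate framed quotients in which $Y$ is not a coset, replace $G$ by one of least dimension.

The subgroup generated by $Y$ surjects onto $A$. If it were proper, it would meet some coordinate $\mathbb G_m$ in a finite group. Then $Y$ would remain a non-coset modulo this $\mathbb G_m$, contradicting minimality. So $Y$ generates $G$. Its image in any moderate quotient of smaller dimension is a coset that generates the quotient. Hence $Y$ is full. Moderate isogenies preserve this property.

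*Roundness.* An isogeny $u$ of $A$ and a nonsingular integer matrix $U$ define an isogeny $f:G\to G'$, where the classes $\eta'$ satisfy $u^*\eta'=U\eta$.

Let $\mathcal E$ be the real span of the moderate endomorphisms of $A$. It is an algebra stable under the Rosati involution, and it has a basis of moderate endomorphisms. So each of its elements lies at moderate distance from an endomorphism. We identify real Néron–Severi classes with symmetric elements of $\operatorname{End}(A)_{\mathbb R}$, with $L$ corresponding to $1$.

Suppose $t\ge1$. Since $\beta$ is generically finite on $Y^{\dim G}$, formula (3.1) shows that $S_Y$ is ample and that $\Delta_Y$ has dimension $t$. By integrality, $S_Y^{\pm1}$ are moderate. By integrality and John's theorem, $\Delta_Y$ lies between two homothetic parallelepipeds of bounded ratio, given by a moderate matrix with moderate inverse.

Take $a$ large and moderate. By rounding, we find moderate $u$ and $U$ such that $u^*L\asymp a^2S_Y$ and $U^{\mathsf T}[-1,1]^t$ is comparable to a translate of $a^2\Delta_Y$. The cycle $f^*f_*Y$ is a sum of $\deg f$ translates of $Y$. Hence the class and polytope of $f_*Y$ are comparable to $a^{-2}\deg f$ times $L$ and the unit cube, respectively. So $f(Y)$ is round.

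Suppose $t=0$. Put $k=\dim Y$ and $P(S)=(S^k\cdot Y)$. The gradient $\nabla P(S)$ corresponds to the curve class $kS^{k-1}\cdot Y$. For moderate integral $S$, this is a moderate endomorphism up to a fixed rational factor. By polynomiality, $\nabla P(S)\in\mathcal E$ for all symmetric $S\in\mathcal E$.

The operator $1-\Pi_Y=1-\nabla P(1)/P(1)$ is positive definite, because the stabilizer of $Y$ is finite. By integrality its inverse is moderate.

Minimize $P(S)/(\det S)^{1-1/(2g)}$ over the $S\in\mathcal E$ with $0<S\le1$. Let $\lambda$ be the least eigenvalue of $S$, with unit eigenvector $\xi$. The Cauchy–Binet formula gives
$$\det(S|_{T_yY})\ge\lambda^{-1}\det S\cdot\operatorname{dist}(\xi,T_yY)^2.$$
After integration, the function being minimized is $\gtrsim\lambda^{-1/2}$. So the minimum is attained at some $S=w^2$ with $w>0$ and $w^{-1}$ moderate.

Put $\Pi=w\nabla P(S)w/P(S)\in\mathcal E$. This is the average of the projections onto the planes $wT_yY$, for the volume form of $S$. Vary $S$ in the direction $-wZw$, where $Z$ is a spectral projection of $\Pi$. Minimality gives $\Pi\le1-1/(2g)$. Finally, round $aw$ to an endomorphism $u$, with $a$ large and moderate. Then $\Pi_{u(Y)}\le1-1/(4g)$. ∎

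We call $(B,f)$ a *chart*. Charts have three further properties.

**(C1)** The map $f$ extends linearly to $\mathcal V(G)\to\mathcal V(G')$, with $\hat h\circ f\lesssim\hat h$. On the first summand, compose with the orthogonal projection onto $B$. On the second, use the matrix of $f$.

**(C2)** If $G$ is framed, then $h(G')\lesssim h(G)$. For the abelian part, use Faltings' isogeny estimate, additivity of $h_{\rm Fal}$, and its lower bound in terms of the dimension. For the extension classes, use $u^*\eta'=U\eta|_B$.

**(C3)** If $G$ is framed, the number of charts of a given moderate size is moderate, up to isomorphism of $G'$. Indeed, $B$, the identity component of $\ker(B\to A')$, and the pulled-back polarization are determined by moderate elements of $\operatorname{End}(A)$. This is a lattice of bounded rank with an integral positive definite form. The remaining data are a finite kernel of moderate order, a moderate matrix, and a solution of $u^*\eta'=U\eta|_B$. Each has moderately many choices.

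## 4. Five lemmas on heights

**Lemma 4.1.** *Let $\overline P,\overline Q$ be nef adelic line bundles on a projective variety of dimension $k$. Suppose that $(P^k)>0$, that $(P^k)\ge2k(P^{k-1}Q)$, and that $\operatorname{ess}(\overline P+\overline Q)<H$. Then some multiple $D(P-Q)$ has a nonzero section $s$ with*
$$\sum_v\log\|s\|_{v,\sup}\le2^{k+2}DH.$$
*In particular, $h_Q\le h_P+2^{k+2}H$ at general points.*

*Proof.* Siu's inequality shows that $P-Q$ is big, so $(P+Q)^k\le2^k(P^k)$. Zhang's inequality [YZ, Theorem 5.3.3] then gives $(\overline P^k\overline Q)\le2^kH(P^k)$. Let $\overline P(c)$ be the twist that adds $c$ to heights. Yuan's inequality [YZ, Theorem 5.2.2] gives
$$\widehat{\operatorname{vol}}(\overline P(c)-\overline Q)\ge(k+1)\big(c(P^k)-kc(P^{k-1}Q)-(\overline P^k\overline Q)\big).\tag{4.1}$$
This is positive for $c=2^{k+2}H$. ∎

**Lemma 4.2.** *Let $Y\subset\mathbb P$ have dimension $k$, let $H\ge1$, and put $D=(k+1)\deg Y$. Either $\operatorname{ess}(Y)\ll H$, or the points of $Y$ of height at most $H$ lie on a hypersurface of degree $2D$ not containing $Y$.*

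*Proof.* Suppose that there is no such hypersurface. Consider the tuples of hyperplanes $(s_0x,\dots,s_kx)$, where $x\in Y$ has height at most $H$ and the $s_i$ are skew-symmetric matrices with roots of unity above the diagonal. These tuples have height $\ll H$.

A form of degree $2D$ vanishing on them vanishes for all skew-symmetric $s_i$, and then for all $x\in Y$. So these forms are exactly the multiples of the Chow form, which has total degree $D$. Their dimension is a proportion $\gg1$ of the dimension of all forms of degree $2D$. Siegel's lemma gives one of height $\ll DH$. By Gelfond's inequality, $h(\mathrm{Chow}_Y)\ll DH$. Now apply Zhang's inequality. ∎

Let $\mu_v$ be the canonical probability measures on $A$. For a rational function $\Phi$ on $A$, put
$$\bar h(\Phi)=\frac{\hat h(\operatorname{div}_\infty\Phi)}{\deg A}+\sum_v\int\log^+|\Phi|_v\,d\mu_v.$$

**Lemma 4.3.** *For every $\epsilon>0$, general torsion points $a$ satisfy $|h(\Phi(a))-\bar h(\Phi)|<\epsilon$.*

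*Proof.* This is the variational principle of [CLT]. On the graph of $\Phi$, put $\overline Q=\Phi^*\overline{\mathcal O}(1)$. By (2.2), $\bar h(\Phi)=(\overline L^g\overline Q)/(L^g)$. Apply Zhang's inequality to $\overline L+\delta\overline Q$, and apply (4.1) to $(\overline L,\delta\overline Q)$. At general points we obtain
$$\delta|h_Q-\bar h(\Phi)|\le h_L+O_\Phi(\delta^2).$$
Take $\delta$ small. ∎

**Lemma 4.4.** *Let $Y\subset A$ contain $0$ and have dimension $y\ge1$, with $\mu(Y)\ll h(A)$. Let $1/\tau\ge2$ be an integer. There are $\nu\ge1$, $N\le2\nu/\tau$ and $F\in H^0(A,NL)$ such that $F|_Y$ is nonzero and lies in $\mathfrak m_{Y,0}^\nu$, and*
$$\sum_v\log\|F\|_{v,\sup}\ll\nu\tau^y\big(h(A)+\log\tau^{-1}\big).$$

*Proof.* Write $h=h(A)$. Put $p=\tau^{-y-1}$, let $D$ be large, and set $\nu=\tau p^2D$ and $N=(p^2+1)D$. Among the monomials of bidegree $(D,D)$ in $\theta(x)$ and $\theta(px)$, choose a maximal family that is linearly independent on $Y$. It has $(1+o(1))N^y\deg Y/y!$ members. We look for $F$ in its span.

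Say $\theta_0(0)\ne0$. Choose local parameters $z$ at $0$ among the functions $\theta_l/\theta_0-\text{const}$. Apply the implicit function theorem to the equations and the group law. We get radii $\varrho_v\le1$, with $\sum\log\varrho_v^{-1}\ll h$, such that on $|z|\le\varrho_v$ the $\theta_l/\theta_0$ are analytic and bounded by $\varrho_v^{-1}$, and
$$|z(x+x')-z(x)-z(x')|\le|z(x)||z(x')|/\varrho_v.$$
At finite places, $[p]$ preserves this polydisc. At infinite places, $[p]$ maps the polydisc of radius $\varrho_v/(2p)$ into it. By Cauchy's inequalities, the Taylor coefficients of order $<\nu$ of the dehomogenized monomials have joint height $\ll Dh+\nu(h+\log p)$.

We require the Taylor polynomial of $F$ of order $<\nu$, viewed as a polynomial in $z$, to vanish on $Y$. This implies $F|_Y\in\mathfrak m_{Y,0}^\nu$. The system has rank at most $(1+o(1))\nu^y\deg Y/y!$. It can be written by evaluating at a dense set of points of $Y$ of height $\ll h$. Its equations then have height $\ll Dh+\nu(h+\log p)$.

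Siegel's lemma and (2.1) give $F$ with $\sum\log\|F\|_{v,\sup}\ll Dh+\tau^y\nu(h+\log p)$. Finally, $D\le\nu\tau^y$. ∎

The next lemma uses Lenstra's trace argument for the different, as in [Ja].

**Lemma 4.5.** *Let $O$ be the ring of integers of a $p$-adic field. Let $A$ be a semistable abelian variety of dimension $g$ over this field, with Néron $g$-form $\Omega$. Let $w_0$ be the absolute value given by a component of the special fibre of a smooth $O$-scheme $\mathcal Y$ of relative dimension $g$. Let $\Omega'$ generate the relative $g$-forms at the generic point of this component.*

*Let $Z$ be geometrically integral and generically finite of degree $\delta$ over the generic fibre of $\mathcal Y$. Let $f:Z\dashrightarrow A$ be a rational map. Then $|f^*\Omega/\Omega'|_w\le|\delta!|^{-1}$ for every extension $w$ of $w_0$.*

*Proof.* By Epp's theorem [Ep], after a finite extension of $O$ a uniformizer of $O$ is also a uniformizer for $w$. Semistability ensures that $\Omega$ remains a Néron form. The residue field of $O$ is perfect, so $O_w$ is a local ring of a smooth $O$-scheme. By the Néron mapping property, $f^*\Omega$ is regular at $w$.

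The form $\Omega'$ is $c$ times a generator at $w$, where $c$ generates the different of $O_w/O_{w_0}$. We may take $c\in O$. Let $e\le\delta$ be the local degree. The trace $e/c$ of $1/c$ is integral, so $|c|\ge|e|\ge|\delta!|$. ∎

## 5. The height gap

**Theorem 5.1.** *If $X\subset G$ is moderate, full and round, then $h(G)\lesssim\mu(X)$.*

### 5.1. Toric fibres and extension classes

**Proposition 5.2.** *Let $t\ge1$, and let $X$ be round of degree $d$, with equation $\sum s_\alpha$. For an integer $p\ge1$ put $\epsilon_p=p^3\mu(X)+h(G)/p$.*

*(a) For general torsion $x\in G$, every component of $(X-x)\cap T$ has essential minimum $\ll\epsilon_p$. The projective point $(s_\alpha(x))_\alpha$ has height $\ll d(\epsilon_p+1)$.*

*(b) We have $h(G)\ll\mu(X)+h(A)$.*

*Proof.* (a) Let $f$ be the quotient by the first coordinate $\mathbb G_m$. By roundness, $f|_X$ is dominant and generically finite of degree $\gg d$. Siu's inequality shows that $C_1f^*(L+M)-(L+M)$ is big on $\overline X$ for some integer $C_1\ll1$.

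Put $p'=2C_1p^2\dim X$. Lemma 4.1 applies to $\overline P=(f\circ[p'])^*\overline{\mathcal O}(1)$ and $\overline Q=[p]^*\overline{\mathcal O}(1)$, with $H\ll p^4\mu(X)+h(G)$. Hence general $z\in X$ with $f(z)$ torsion satisfy $\hat h(z)\ll\epsilon_p$.

For general torsion $x$, such points are dense in every component of $X\cap(x+T)$. The last assertion follows by applying the inequalities of Zhang and Gelfond to the Laurent polynomial $\sum s_\alpha(x)u^\alpha$.

(b) We may assume $g>0$. Put $e=s_\alpha/s_{\alpha'}$. Write $\operatorname{div}e=\pi^*(D_1-D_2)$, with $D_1,D_2$ effective and without common components. The function $e(x+x')/(e(x)e(x'))$ descends to $A^2$. Its poles contain $D_1\times A$ and its zeros contain $D_2\times A$. Apply (a) and Lemma 4.3 to this function and its inverse. We get $\hat h(D_i)\ll d(\epsilon_p+1)$.

Let $h_{D_i}$ be the canonical height of $\mathcal O(D_i)$. The measures $\mu_v$ are translation invariant. A rigidified canonical bundle has zero intersection with $\overline L^g$, as one sees by pulling back its even and odd parts by $[2]$. So (2.2) gives
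$$0\le\hat h(D_i-a)=\hat h(D_i)+\deg(A)\,h_{D_i}(a)\qquad(a\in A).$$

Put $c=\sum(\alpha_j-\alpha'_j)c_j$. The heights $h_{D_1}$ and $h_{D_2}$ have the same quadratic part, which is $\ll d\,h_L$. They differ by $\pm2\langle\cdot,c\rangle$. Adding the inequalities for $(D_1,\pm a)$ and $(D_2,\mp a)$ gives
$$|\langle a,c\rangle|\ll d\,h_L(a)+d(\epsilon_p+1).$$
Optimizing over rational multiples $a$ of $c$ gives $h_L(c)\ll d^2(\epsilon_p+1)$.

By convexity, this holds with $\alpha-\alpha'$ replaced by any point of $\Delta_X-\Delta_X$. Roundness now gives $h_L(c_j)\ll\epsilon_p+1$ for all $j$. Take $p$ to be a large constant. ∎

Suppose from now on that Theorem 5.1 fails, so that $\mu(X)/h(G)$ is negligible. By Proposition 5.2(b), $h(G)\ll h:=h(A)$.

Call a quantity *small* if it is at most a negligible multiple of $h$. Call a variety small if it is moderate and has small essential minimum. Products of small varieties, and their images under moderate homomorphisms, are small.

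### 5.2. The case where $h$ is moderate

Here small means negligible. A small subvariety of a torus is a coset, because a non-coset $Y$ in a torus satisfies $\mu(Y)\ge(2\deg Y)^{-O(1)}$ [DP99, AV].

**Suppose $t\ge2$.** By Proposition 5.2(a), the fibres of $X$ over general torsion points of $A$ are unions of positive-dimensional cosets. This contradicts Lemma 3.1.

**Suppose $t=1$.** Let $\vartheta$ be an invariant $1$-form that is nonzero on $T$. On $X$, express it in terms of a basis of invariant forms of $A$. Some coefficient $\varphi\in\overline{\mathbb Q}(X)$ is nonconstant, since the stabilizer of $X$ is finite. Let $D\ne\emptyset$ be the union of the prime divisors of $A$ over which $\varphi$ has a pole.

Choose torsion points $b_0,\dots,b_{g+1}\in G$ such that the divisors $D-\pi(b_i)$ have pairwise no common component. Let $Z$ be a component, dominating $A$, of the fibre product of the $X-b_i$ over $A$. Its image in $T^{g+1}$ under $(x_i-x_0)_i$ has dimension at most $g$. This image is small by Proposition 5.2(a), so it is a coset.

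Hence $\sum n_ix_i$ is constant on $Z$ for some integers $n_i$, not all zero. Pulling back $\vartheta$ gives $\sum n_i\varphi(x_i+b_i)=0$. But a term with $n_i\ne0$ has a pole at which all the other terms are regular. This is a contradiction.

**Suppose $t=0$.** Put $k=\dim X$ and $d=\deg X$. Apply Lemma 4.4 to $X-X$, which has dimension at least $k+1$. Choose a smooth point $x\in X$ of small height such that $F$ is nonzero on $X'=X-x$.

By the matrix lemma [Au], the average over the infinite places of the inverse square of the injectivity radius is $\ll h$. So at half of these places the injectivity radius is at least some $\rho\le1$ with $\rho^{-2}\ll h$. Fix such a place.

For $\varrho\le\rho/2$, let $\chi$ be a cutoff equal to $1$ on the ball $B(0,\varrho)$ and supported in $B(0,2\varrho)$, with $|dd^c\chi|\ll\varrho^{-2}\omega$. Put $u=\log(\|F\|_{\sup}/\|F\|)\ge0$. The Poincaré–Lelong formula and Lelong's monotonicity theorem give
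$$\varrho^{-2}\int_{X'}u\,\omega^k\gg\int_{\operatorname{div}F|_{X'}}\chi\omega^{k-1}-N\int_{X'}\chi\omega^k\ge c\nu\varrho^{2k-2}-Nd(2\varrho/\rho)^{2k},$$
where $c>0$ is a constant. Take $\varrho^2$ to be a small constant times $\tau\rho^{2k}/d$. Then $\int_{X'}u\,\omega^k\gtrsim\nu\tau^k$.

Since $\hat h(\operatorname{div}F|_{X'})\ge0$, formula (2.2) yields
$$\tau^k\lesssim\tau^{-1}\hat h(X')+\tau^{k+1}(h+\log\tau^{-1}),$$
with implied factor independent of $\tau$. This is false when $1/\tau$ is moderate and large enough.

### 5.3. The case where $h$ is not moderate

Now every moderate quantity is small. Call a rational function $\Phi$ on a power of $A$ *small* if its polar divisor is moderate and $\bar h(\Phi)$ is small. By Lemma 4.3, small functions are stable under field operations, torsion translations, and restriction to coordinate slices through general torsion points.

Let $\mathfrak b\subset\operatorname{Lie}A$ be the space of invariant vector fields that kill all small functions on $A$. At most $g$ functions suffice to define it. So $\mathfrak b=\operatorname{Lie}B$ for a moderate abelian subvariety $B$. Restricting to slices shows that $\mathfrak b^j$ kills every small function on $A^j$.

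**Lemma 5.3.** *We have $\mathfrak b\ne0$.*

*Proof.* Suppose $\mathfrak b=0$, and let $\Omega$ be a nonzero invariant $g$-form. Using torsion translates, we find small functions $y_1,\dots,y_g$ with
$$J=dy_1\wedge\dots\wedge dy_g/\Omega\ne0.$$

The irreducible relation between $y(x)$, $y(x')$ and $y_j(x+x')$ has moderate degree. It has small height, because its zero set contains a dense set of points of small height. Implicit differentiation shows that each $\partial y_j(x+x')/\partial y_i(x)$ is small. Hence so is their determinant $J(x+x')/J(x)$. By symmetry, $J(x')/J(x)$ is small. After restricting to a slice and rescaling $\Omega$, we may assume that $J$ is small.

The irreducible relation $p_0(y)+\dots+p_e(y)J^e=0$ then has moderate degree and small height. Let $\delta$ be the degree of $y:A\dashrightarrow\mathbb A^g$, which is moderate. Let $\|\Omega\|_v$ be the norms that define the Faltings height, over a field of semistable reduction. Write $|p_i|_v$ for the largest absolute value of a coefficient of $p_i$.

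At a finite place, apply Lemma 4.5 to the Gauss norm on $\mathbb A^g$. This gives
$$\tfrac1e\log(|p_e|_v/|p_0|_v)\le\log\|\Omega\|_v-\log|\delta!|_v.$$

At an infinite place, $\|\Omega\|_v^2$ is $\gg$ the integral of $|p_e(y)/p_0(y)|^{2/e}$ over the unit polydisc. The mean of $\log|p_i(y)|$ there is $\log|p_i|_v+O(\deg p_i)$. So Jensen's inequality gives the same bound, with a moderate error term.

Summing over $v$ shows that $h_{\rm Fal}(A)=-\sum_v\log\|\Omega\|_v$ is at most a small quantity. This is absurd. ∎

We finish the proof of Theorem 5.1 by showing that $\mathfrak b=0$.

**Suppose $t\ge1$.** Fix $\alpha_0\in I$ and put $e_\alpha=s_\alpha/s_{\alpha_0}$. By Proposition 5.2(a), the following functions descend to small functions on $A$:

- the functions $e_\alpha(x+b)/e_\alpha(x)$, for torsion $b\in G$;
- the monomials of weight zero in at most $t+1$ of the $e_\alpha$, with moderate integer exponents.

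Let $\xi\in\operatorname{Lie}G$ project into $\mathfrak b$. By the first family, $\xi e_\alpha/e_\alpha$ is invariant under torsion translations, so it is constant. By the second, this constant is a linear function of $\alpha-\alpha_0$. After subtracting an element of $\operatorname{Lie}T$, the field $\xi$ kills every $e_\alpha$. It is then tangent to the stabilizer of $X$, so it is zero. Thus $\mathfrak b=0$.

**Suppose $t=0$.** In the next two lemmas, $Z$ is a small subvariety of a power of $A$. The maps $f,f_1$ are homomorphisms to another power $A'$, given by bounded integer matrices.

**Lemma 5.4.** *If $f(Z)=A'$, the components of the fibres of $f|_Z$ over general torsion points are uniformly small.*

*Proof.* Put $k=\dim Z$ and $e=k-\dim A'$. Given integers $p,p'$, let $\ell$ be a general linear projection to $\mathbb P^e$ whose coefficients are roots of unity. On a resolution, put
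$$\overline P=(f\circ[p'])^*\overline{\mathcal O}(1)+(\ell\circ[p'])^*\overline{\mathcal O}(1),\qquad\overline Q=[p]^*\overline{\mathcal O}(1).$$
Then $(P^k)\ge p'^{2k}$ and $(P^{k-1}Q)\lesssim p'^{2k-2}p^2$. So Lemma 4.1 applies for some $p'\lesssim p$, with $H\ll p'^2\mu(Z)+h$.

Hence $\hat h(z)\lesssim\mu(Z)+h/p^2$ for general $z$ such that $f(z)$ is torsion and $\ell(p'z)$ has roots of unity as coordinates. These points are dense in each component of the fibre over a general torsion point. Take $1/p$ negligible. ∎

**Lemma 5.5.** *Suppose that $f|_Z$ is dominant and generically finite. Let $\Omega$ be a nonzero invariant top form on $A'$, and put $\varphi=f_1^*\Omega/f^*\Omega$. The coefficients of the characteristic polynomial of $\varphi$ over $\overline{\mathbb Q}(A')$ are small functions.*

*Proof.* Let $\delta=\deg f|_Z$, and let $\Phi$ be one of the coefficients.

*Local terms.* At an infinite place,
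$$\int\sum_{f(z)=a}|\varphi(z)|^2\,d\mu_v(a)=\deg f_1|_Z.$$
So $\int\log^+|\Phi|\,d\mu_v$ is moderate.

At a finite place, $\mu_v$ is supported on the skeleton of $A'$ [Gu], where $\log^+|\Phi|$ is continuous. Components of Néron models over finite extensions give a dense set of points of the skeleton. Lemma 4.5 therefore bounds the integral by $-\delta\log|\delta!|_v$. The sum of all the local terms is moderate.

*Poles.* Work on the normalization of $A'$ in $\overline{\mathbb Q}(Z)$. Along a divisor of ramification index $e$, the form $f_1^*\Omega$ is regular and $f^*\Omega$ vanishes to order $e-1$. So $\operatorname{div}_\infty\Phi$ is at most $\delta$ times the reduced branch divisor, which is moderate. It remains to show that each component $E$ of the branch divisor is small.

In a Galois closure, choose a divisor over $E$ and an element $\sigma$ of its inertia group that does not fix $\overline{\mathbb Q}(Z)$. The projection to $Z$ and its composite with $\sigma$ define a non-diagonal component $Z'$ of $Z\times_{A'}Z$ dominating $A'$. The image of the chosen divisor is a divisor $R\subset Z'$ that lies in the diagonal and maps onto $E$.

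By Lemma 5.4, $Z'$ is small. Its image under $(z,z')\mapsto z-z'$ is small, has positive dimension, and contains $0$. Apply Lemma 4.4 to this image. The pullback of $F$ to $Z'$ is nonzero and vanishes to order at least $\nu$ along $R$. By (2.2) and Zhang's inequality,
$$\hat h(R)\lesssim\tau^{-1}\mu(Z')+\tau(h+\log\tau^{-1}).$$
For a suitable negligible $\tau$, the right side is small. So $R$ and $E$ are small. ∎

Replace $X$ by a small full subvariety of $A$ of maximal dimension. Roundness is no longer needed. If $Y$ is small of positive dimension, then $X-Y$ is small and contains a translate of $X$. It has larger dimension than $X$, because the stabilizer of $X$ is finite. Maximality forces $X-Y=A$.

Suppose that $\beta:X^j\to A^{j-1}$ is dominant with positive-dimensional fibres, as it is for $j=1$. By Lemma 5.4, the fibre over a general torsion point $a$ has a small component. Identify this component with its last projection $Y\subset X$. The image of $X^{j+1}$ contains $\{a\}\times(Y-X)=\{a\}\times A$. So $X^{j+1}\to A^j$ is dominant as well, and its fibres have smaller dimension. Therefore $\beta:X^m\to A^{m-1}$ is dominant and generically finite for some $m$ with $2\le m\le g$.

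Write its Jacobian as $J(x,y)$, with $x\in X$ and $y\in X^{m-1}$. It vanishes when $x_1=x_2$, because the intersection of the tangent spaces then has codimension at most $(m-1)\operatorname{codim}X<g$. The locus $x_1=x_2$ dominates both $X$ and $X^{m-1}$. So $J$ is not a product $J_1(x)J_2(y)$ of rational sections. Equivalently, $J(x,y')/J(x,y'')$ is a nonconstant function of $x$ for general $y',y''$.

Apply Lemma 5.5 to $Z=X^{2m}$, with
$$f=(\beta(x,y),\beta(x',y')),\qquad f_1=(\beta(x,y'),\beta(x',y)).$$
It shows that
$$\varphi=\pm\frac{J(x,y')J(x',y)}{J(x,y)J(x',y')}$$
is algebraic over the functions killed by $\mathfrak b^{2m-2}$. So $\varphi$ is killed by the lifts of these vector fields through $f$. Divide two specializations of $\varphi$, at $y'$ and at $y''$. We find that $J(x,y')/J(x,y'')$ is killed by the lifts of $\mathfrak b^{m-1}$ to $X^m$.

If $B\ne0$, fullness gives $T_xX+\mathfrak b=\operatorname{Lie}A$ for general $x$. Given $\xi_1\in T_{x_1}X$, we can then choose $\xi_i\in T_{x_i}X$ with $\xi_i-\xi_1\in\mathfrak b$. So the first components of the lifts span $T_{x_1}X$, and the ratio above is constant. This is a contradiction. Hence $\mathfrak b=0$, and Theorem 5.1 is proved. ∎

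## 6. A Mumford inequality

By Theorem 5.1, a moderate, full and round $X$ has $\inf_x\mu(X-x)>0$. After a translation we may therefore assume that $X$ is *centred*, meaning that $\mu(X)\le2\mu(X-x)$ for all $x$.

**Proposition 6.1.** *There is a constant $c'=c'(n)>0$ with the following property. If $X$ is moderate, full, round and centred, then for every $x\in G$ the set*
$$\{z\in X:\hat h(z-x)\le c'(\hat h(x)+\mu(X))\}$$
*lies in a moderate proper closed subset of $X$.*

*Proof.* Consider the isogeny given by $[a]$ on $A$ and $[a^2]$ on $T$, whose target has extension classes $a\eta_j$. It multiplies $\hat h$ by $a^2$, and it preserves roundness and $h(A)$. By Theorem 5.1, a moderate choice of $a$ reduces us to the case $h(A)\le\mu(X)$. Proposition 5.2(b) then gives $h(G)\ll\mu(X)$.

Let $m=\dim G$. On a compactification of $X^m$, let $\overline Q$ be the sum of the pullbacks of $\overline{\mathcal O}(1)$ from the factors. Let $\overline P$ be a large constant multiple of the analogous bundle pulled back by $\beta$. Lemma 3.3 verifies the hypotheses of Lemma 4.1. So general points of $X^m$ satisfy
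$$\hat h(x_1)\ll\sum\hat h(x_i-x_{i+1})+\mu(X).$$
Put $\mu'=\mu(X-x)$, and choose such a point with $\hat h(x_i-x)\le2\mu'$ for all $i$. We obtain $\hat h(x)+\mu(X)\ll\mu'$.

Let $Y=[p](X-x)$, so that $\mu(Y)\ge p\mu'$. If $\hat h(z-x)\le\mu'/p^2$, then $p(z-x)$ has Weil height $\ll\mu'$, with a constant independent of $p$. For a large constant $p$, the first alternative of Lemma 4.2 is impossible. Pull back the hypersurface given by the second. ∎

## 7. A Vojta inequality

In this section, the exponents in $\lesssim$ depend only on $n$.

**Proposition 7.1.** *There are constants $c'',C>0$, depending only on $n$, with the following property. Let $m=\dim G$, and let $Y_1,\dots,Y_m$ be round of degree at most $q$. Let $x_i\in Y_i$ and $H_i=\hat h(x_i)$. Suppose that $0<\gamma\le q^{-C}$ and*
$$\mu(Y_i)+h(G)\le\gamma H_i,\qquad H_{i+1}\ge q^CH_i,\qquad\hat h(x_i^*-x_{i+1}^*)\le c''.$$
*Then some $x_i$ lies on a subvariety $Y'\subsetneq Y_i$ with $\deg Y'\le q^C$ and $\mu(Y')\le q^C\gamma H_i$.*

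*Proof.* Call a form a *witness* if, for some $i$, it has moderate degree and height $\lesssim\gamma H_i$, and it vanishes at $x_i$ but not on $Y_i$. By arithmetic Bézout, it suffices to find a witness. Put $y_i=\dim Y_i$ and $y=\sum y_i$.

**Step 1: local coordinates.** For each $i$, choose general linear coordinates $Z_j$ on $\mathbb P$, with roots of unity as coefficients. Then $Z_0(x_i)\ne0$, and the projection $(Z_0:\dots:Z_{y_i})$ is finite on $\overline Y_i$.

Each further coordinate $Z_j$ satisfies an irreducible monic relation $F_j(Z_0,\dots,Z_{y_i},Z_j)$ of moderate degree and height $\lesssim\gamma H_i$. If $\partial F_j/\partial Z_j$ vanishes at $x_i$, it is a witness. So we may assume that $Y_i$ is smooth at $x_i$ and that the projection is étale there.

The implicit function theorem gives polydiscs in $Y_i$ around $x_i$, of radii $\varrho_{i,v}\le1$, with
$$\sum_v\log\varrho_{i,v}^{-1}\lesssim H_i.$$
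We may shrink them, keeping this bound, so that each $W_{\alpha,l}/Z_0$ moves by less than the smallest nonzero absolute value of these functions at $x_i$. At infinite places we use half of this value. By (2.1), $\lambda_v$ then varies by $O(\kappa_v)$ on the polydisc. Also, the theta coordinate that is largest at $x_i$ satisfies $\log\|\theta_l\|_v=O(\kappa_v)$ throughout the polydisc.

**Step 2: intersection numbers.** Choose $H$ very large, and put $a_i=\lceil\sqrt{H/H_i}\rceil$ and $b_i=a_i^2$. On a normal compactification $\mathcal Y$ of $\prod Y_i$ resolving the maps below, define, with canonical metrics,
$$V=\sum_{i<m}\big((a_ix_i-a_{i+1}x_{i+1})^*L+(b_ix_i-b_{i+1}x_{i+1})^*M\big),$$
$$N=\sum b_i(L_i+M_i),\qquad N_L=\sum b_iL_i.$$
Let $V_1=\beta^*(L+M)$. We prove the homogeneity relation
$$(V^y)=\Big(\prod b_i^{y_i}\Big)(V_1^y),\tag{7.1}$$
which goes back to Vojta [Vo].

Choose smooth projective toric compactifications $\mathcal F_i$ of $T$ such that the closure of $Y_i$ in $G\times^T\mathcal F_i$ meets all $G$-orbits properly. They exist by Tevelev's theorem [Te], applied over a finite cover of $A$ by very affine open sets that trivialize $G$. Let $\zeta$ be the cohomology class of the product of these closures. On every smooth toric modification, $\zeta$ pulls back to the class of the strict transform, since the boundary part of the preimage has dimension less than $y$.

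The real Lie group $G(\mathbb C)$ is isomorphic to $T(\mathbb C)\times A(\mathbb C)$. This identifies our compactification topologically with $\prod(\mathcal F_i\times A)$. Let $e$ be the self-map given by $([b_i],[a_i])$ on the $i$-th factor. It acts on $H^{2j}(\mathcal F_i\times A)$ as multiplication by $b_i^j$. Hence
$$e^*\zeta=(\deg e)\Big(\prod b_i^{-y_i}\Big)\zeta.$$
The map $e$ lifts to a map between suitable toric modifications, and there $V=e^*V_1$ in cohomology. Integrating $e^*(V_1^y\zeta)$ gives (7.1).

By Lemma 3.3, we conclude that $(V^y)\gg(N^y)$.

Next, $4N-V$ has a nonzero section with $\sum_v\log\|\cdot\|_{v,\sup}\ll b_1h(G)\ll\gamma H$. For the $L$-part, use theta functions and the identity
$$2b_iL_i+2b_{i+1}L_{i+1}-(a_ix_i-a_{i+1}x_{i+1})^*L=(a_ix_i+a_{i+1}x_{i+1})^*L.\tag{7.2}$$
For the $M$-part, use the section $1$. It has norm at most $1$ by the triangle inequality, so it is regular.

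**Step 3: a small section.** For an integer $j\ge1$, the bundle $L+jM$ is the pullback of $L+M$ from the pushout of $G$ along $[j]:T\to T$. This pushout has height at most $j^2h(G)$. By (2.1), $M+L/j$ becomes nef after a change of metrics of total size $O(jh(G))$.

Let $1/\delta$ be a large constant integer. Apply this remark with $j=b_i/\delta$, together with the parallelogram law. It shows that
$$P=V+4\delta N_L,\qquad Q=\delta N+4\delta N_L$$
become nef after changes of metrics of total size $O(\gamma H)$.

By Step 2, $(P^y)\gg(N^y)$ and $(P^{y-1}Q)\ll\delta(N^y)$, with constants independent of $\delta$. Also $\operatorname{ess}(\overline P+\overline Q)\ll\gamma H$. Lemma 4.1 gives a nonzero section $s$ of some $D(V-\delta N)$ with
$$\sum_v\log\|s\|_{v,\sup}\ll D\gamma H.$$

**Step 4: the index.** Take $c''=\delta/4$. For large $H$, the height of $x=(x_i)$ with respect to $V-\delta N$ is at most $-\delta H$.

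Among the nonzero Taylor coefficients of $s$ at $x$, choose $s_\iota$, with $\iota=(\iota_1,\dots,\iota_m)$, of least weight $\sigma=\sum|\iota_i|/(Db_i)$. It is a well-defined element of the fibre at $x$. The product formula gives
$$\sum_v\log\|s_\iota\|_v\ge D\delta H.$$

On the product of the polydiscs at $v$, the bundle $D(\delta N-V)$ has an analytic section $\psi$, nonzero at $x$, with
$$\log\|\psi\|\le\log\|\psi(x)\|+O(Db_1\kappa_v).$$
To construct it, use the section $1$ for the $M$-part. For the $L$-part, use (7.2), and take in each factor the theta coordinate that is largest at $x$. Negative powers occur only for the $L_i$, and Step 1 controls these.

Apply Cauchy's inequality to the function $s\psi$ and sum over $v$. We get
$$D\delta H\le O(D\gamma H)+\sum_i|\iota_i|\sum_v\log\varrho_{i,v}^{-1}.$$
The last term is $\lesssim\sigma DH$. Hence $\sigma\gtrsim1$.

**Step 5: the product theorem.** Multiply $s$ by a section of $D((4+\delta)N-V)$ constructed as in Step 2. We get a nonzero section of $4DN$. Take its norm along $\mathcal Y\to\prod\mathbb P^{y_i}$, a map of moderate degree $\Delta$. The result is a nonzero form $F$ of multidegree $d_i=4D\Delta b_i$.

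The monic relations $F_j$ compare the metrics upstairs and downstairs, with total error $\lesssim D\sum b_i\gamma H_i$. So $h(F)\lesssim D\gamma H$. A section divides its norm, and the projection is étale at $x$. Hence $F$ has index at least $\sigma/(4\Delta)\gtrsim1$ at the image of $x$.

We use Evertse's explicit form of Faltings' product theorem [Ev]. Suppose that $F$ has index at least $\epsilon\in(0,1]$ at $(z_i)$, and that $d_i/d_{i+1}\ge(2/\epsilon)^{O(1)}$. Then some $z_i$ lies on a proper subvariety $E\subset\mathbb P^{y_i}$ with
$$\deg E\le(2/\epsilon)^{O(1)},\qquad d_i\,h(E)\le(2/\epsilon)^{O(1)}\Big(h(F)+\sum d_j\Big).$$
In our situation $\sum d_j\lesssim D\gamma H$. So $E$ is moderate and $h(E)\lesssim\gamma H_i$. A specialization of its Chow form is a witness. ∎

## 8. Counting

### 8.1. Proof of Theorem 2

**Proposition 8.1.** *There is $C=C(n)$ with the following property. Let $G$ be polarized, not necessarily framed. Let $X\subset G$ have degree $d$ and not be a coset, and put $q=2d$. Then*
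$$\Sigma=X\cap\big(\Gamma+\{\hat h\le q^{-C}\}\big)$$
*is contained in a union of at most $q^CC^r$ proper closed subsets of $X$, each of degree at most $q^C$.*

*Proof.* Consider a sequence of counterexamples with $C\to\infty$. Then $\Sigma$ lies within negligible distance of a subspace of $\mathcal V(G)$ of dimension $O(r+1)$. By (C1), this property is preserved by a translation and by a chart.

Moderate closed sets pull back to moderate closed sets. So by Lemma 3.4 we may assume that $G$ is framed and that $X$ is full, round and centred. Enlarge $q$ moderately so that $\deg X\le q$. By Lemma 3.1, we may remove the Ueno locus from $\Sigma$.

We use the following covering fact. In a normed space of dimension $O(r+1)$, a ball of constant radius is covered by $O(1)^{r+1}$ sets of any prescribed constant diameter.

**A subvariety through each large point.** Let $k=\dim X$, and let $\Lambda$ be a large constant. For $0\le j\le k$, put
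$$q_j=q^{\Lambda^{k-j}},\qquad\gamma_j=q_0^{-3^j}.$$
Call $x\in\Sigma$ *large* if $\mu(X)+h(G)\le\gamma_k\hat h(x)$.

For large $x$, choose a subvariety $Y_x\subset X$ through $x$, of least possible dimension $j$, such that
$$\deg Y_x\le q_j,\qquad\mu(Y_x)\le\gamma_j\hat h(x).$$
The variety $X$ qualifies and $\{x\}$ does not, so $j\ge1$. Since $x$ is outside the Ueno locus, $Y_x$ is not a coset.

Write $Q=q_j$. The exponents $O(1)$ in powers of $Q$ below do not depend on $\Lambda$. Note that $q_{j-1}=Q^\Lambda$, that $\gamma_{j-1}\le Q^{-\Lambda}$, and that $\gamma_j=\gamma_{j-1}^3$.

Choose $y_x\in Y_x$ with $\hat h(y_x)\le2\gamma_j\hat h(x)$. By Lemma 3.4 there is a chart $f$ of size $Q^{O(1)}$, with target $G'$, such that $Y'_x=f(Y_x-y_x)$ is round. Put $x'=f(x-y_x)$. By (C2),
$$\mu(Y'_x)+h(G')\le Q^{O(1)}\gamma_j\hat h(x).$$

Suppose that $x'$ lies on a subvariety $Y''\subsetneq Y'_x$ of degree $Q^{O(1)}$. Take a component through $x$ of its preimage in $Y_x$. This component has degree $Q^{O(1)}\le q_{j-1}$. By arithmetic Bézout in $G\times G'$, its essential minimum is at most $Q^{O(1)}(\mu(Y'')+\gamma_j\hat h(x))$. The minimality of $j$ therefore gives
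$$\mu(Y'')\ge Q^{-O(1)}\gamma_{j-1}\hat h(x).\tag{8.1}$$
Taking $Y''=\{x'\}$ and using (C1), we get
$$Q^{-O(1)}\gamma_{j-1}\hat h(x)\le\hat h(x')\le Q^{O(1)}\hat h(x).\tag{8.2}$$
Thus $\mu(Y'_x)+h(G')$ and $\hat h(f(y_x))$ are both at most $\gamma\hat h(x')$, with $\gamma=Q^{O(1)}\gamma_{j-1}^2$.

**Few scales occur.** Sort the large points by $j$ and by chart. By (C3), there are moderately many classes. Within a class, the vectors $(x')^*$ are bounded. For large $\Lambda$, they lie within a prescribed small constant distance of a fixed subspace of dimension $O(r+1)$. Split each class into $O(1)^{r+1}$ cells on which $\hat h((x_1')^*-(x_2')^*)\le c''$.

A cell cannot contain $\dim G'$ points whose successive height ratios all exceed a sufficiently large moderate number. Otherwise, by (8.2), Proposition 7.1 would apply to their images. For one of these points $x$, it would give a subvariety $Y''$ with
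$$\mu(Y'')\le Q^{O(1)}\gamma_{j-1}^2\hat h(x).$$
This contradicts (8.1) when $\Lambda$ is large.

So the heights in each cell lie in moderately many dyadic intervals. The points that are not large satisfy $\hat h(x)\lesssim\mu(X)$, by Theorem 5.1. Altogether, the numbers $\hat h(x)+\mu(X)$ for $x\in\Sigma$ lie in $q^{O(1)}O(1)^{r+1}$ intervals $[R,2R]$ with $R\ge\mu(X)\gtrsim1$.

**Each scale.** The points belonging to one such interval can be split into $O(1)^{r+1}$ sets on which $\hat h(z-x)\le c'R$. By Proposition 6.1, each of these sets lies in a moderate proper closed subset of $X$.

We have covered $\Sigma$ by $q^{O(1)}O(1)^{r+1}$ moderate proper closed subsets. This contradicts the choice of the sequence. ∎

Theorem 2 follows by induction on $\dim X$. If $X$ is a coset, there is nothing to prove. Otherwise apply Proposition 8.1, and then apply the induction hypothesis to each component of the resulting closed sets. There are at most $n$ rounds. All degrees remain $(2d)^{O(1)}$, and each round multiplies the number of varieties by at most $(2d)^{O(1)}O(1)^r$. ∎

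### 8.2. Proof of Theorem 1

Replace $L$ by an algebraically equivalent symmetric bundle. This does not change degrees.

The bundle $3L+M$ is very ample. So over $\overline{\mathbb Q}$, Proposition 8.1 gives integers $D\le(2d)^{O(1)}$ and $N\le(2d)^{O(1)}O(1)^r$ with the following property. If $X$ is not a coset, then $X\cap\Gamma$ is covered by the divisors of $N$ nonzero elements of
$$E=H^0(\overline X,D(3L+M)).$$
By the same induction as above, it suffices to prove this statement over $K$.

Suppose that it fails over $K$. Covering a given point is a closed condition on $\mathbb P(E)^N$. By noetherianity, the statement already fails for a finite set $\Sigma\subset X(K)\cap\Gamma$. This means that in every partition of $\Sigma$ into $N$ parts, evaluation on one of the parts is injective on $E$.

Spread out $G$, $L$, $X$ and $\Sigma$ over a $\overline{\mathbb Q}$-variety. On a dense open subset of the base, the following hold:

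- the fibres of $X$ are integral of degree $d$;
- $\dim(X-X)>\dim X$ in each fibre, so the fibres are not cosets;
- the formation of $E$ commutes with base change;
- the finitely many injective evaluation maps remain injective.

Specialize at a $\overline{\mathbb Q}$-point of this open set. The image of $\Sigma$ generates a group of rank at most $r$. This contradicts the statement over $\overline{\mathbb Q}$. ∎
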